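\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,fullpage}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bu}{\mathbf u}
\newcommand{\ar}{\mathsf{ar}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\begin{document}

\title{A $C(K)$ space that is not an absolute Lipschitz retract}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
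Lindenstrauss conjectured in 1964 that for every compact Hausdorff space $K$, the Banach space $C(K)$ is a Lipschitz retract of every metric space that contains it. We disprove this conjecture. There is a scattered compact space $K$ of cardinality $\aleph_1$ for which the unit ball of $C(K)$ is not even a uniform retract of the unit ball of its bidual. The proof applies two steps that have analogues in the proof of Bourgain's discretization theorem, almost extension and a pigeonhole argument over scales, to functions indexed by tuples of countable ordinals.

We also settle the conjecture for the space $\ell_\infty/c_0=C(\beta\N\setminus\N)$, where it turns out to be independent of ZFC. Under the continuum hypothesis $\ell_\infty/c_0$ is an absolute Lipschitz retract, while in a suitable ccc forcing extension it is not an absolute uniform retract.
\end{abstract}

\section{Introduction}

For a metric space $Y$, let $\ar(Y)$ be the infimum over those $L\in[1,\infty]$ such that every metric space $M$ containing $Y$ isometrically admits an $L$-Lipschitz retraction onto $Y$. When $\ar(Y)<\infty$ one calls $Y$ an absolute Lipschitz retract. All Banach spaces below are real, and $B_Y$ is the closed unit ball of a Banach space $Y$. Suppose that $Y=C(K)$, where $K$ is a compact Hausdorff space. A real-valued Lipschitz function extends to any larger metric space with the same constant. Applying this at each point of $K$ shows that the inclusion of $C(K)$ in $\ell_\infty(K)$ extends to a $1$-Lipschitz mapping on any $M\supseteq C(K)$. Hence $\ar(C(K))$ is the infimal Lipschitz constant of a retraction from $\ell_\infty(K)$ onto $C(K)$. In other words, we are asking whether one can replace bounded functions by continuous ones, in a Lipschitz manner, without moving the functions that are already continuous.

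Lindenstrauss~\cite{Lin64} proved that this can be done when $K$ is metrizable, and he conjectured that it can be done for every compact Hausdorff space $K$; see~\cite[Ch.~1]{BL00} for an account of his theorem. Kalton~\cite{Kal07} obtained the optimal bound $\ar(C(K))\le 2$ for metrizable $K$. The recent preprint~\cite{MonNor}, which recalls the conjecture, extends this bound to all monotonically normal compact spaces, a class that contains the ordinal intervals. The conjecture also holds for scattered compact spaces of finite height, since then $C(K)$ is Lipschitz equivalent to a space $c_0(\Gamma)$ by~\cite{DGZ90}, and $c_0(\Gamma)$ is an absolute Lipschitz retract~\cite{Lin64}.

The closest negative result is due to Kalton~\cite{Kal11}, who found a nonseparable Banach space that is not a uniform retract of its bidual. His example is an $M$-space that Benyamini~\cite{Ben77} had constructed precisely because it is not isomorphic to any $C(K)$ space, and it does not decide the conjecture. Our first purpose is to show that the conjecture is false. We will in fact exclude all uniformly continuous retractions, so we use the following terminology.

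\begin{definition}
A \emph{ball retraction} for a compact Hausdorff space $K$ is a mapping $R:B_{\ell_\infty(K)}\to C(K)$ such that $R(f)=f$ for every $f\in B_{C(K)}$. For any mapping $R$ between subsets of normed spaces and any $t>0$, write $w_R(t)=\sup\{\|R(u)-R(v)\|:\ \|u-v\|\le t\}$.
\end{definition}

\begin{theorem}\label{thm:main}
There is a scattered compact Hausdorff space $K$ of cardinality $\aleph_1$ that has no uniformly continuous ball retraction. In particular, $\ar(C(K))=\infty$.
\end{theorem}

The cardinality in Theorem~\ref{thm:main} is the least possible, since countable compact Hausdorff spaces are metrizable. The space $K$ is explicit. It is the one-point compactification of a disjoint union of compact spaces $\{K_{m,k}\}_{m,k\in\N}$, and each $K_{m,k}$ consists of step functions on $\omega_1$ that are nondecreasing up to an additive error of $1$. We will prove that every ball retraction $R$ for $K_{m,k}$ satisfies
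\begin{equation}\label{eq:quantitative}
2w_R\left(\frac1m\right)+2m\,w_R\left(\frac1k\right)\ge 1.
\end{equation}
Taking $k=m^2$ in~\eqref{eq:quantitative} gives $\ar(C(K_{m,m^2}))\ge m/4$.

The bidual of $C(K)$ is the dual of an $L_1$ space, and is therefore $1$-injective. Thus the canonical embedding of $C(K)$ into $C(K)^{**}$ extends to a linear operator of norm one on $\ell_\infty(K)$. By composing with this operator we obtain the following consequence of Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:bidual}
For the space $K$ of Theorem~\ref{thm:main}, there is no uniformly continuous retraction from $C(K)^{**}$ onto $C(K)$, and none from $B_{C(K)^{**}}$ onto $B_{C(K)}$.
\end{corollary}

The obstruction that we exhibit concerns \emph{almost} extension. A basic step in the proof of Bourgain's discretization theorem~\cite{Bou87}, in the form presented by Giladi, Naor and Schechtman~\cite{GNS12}, is a lemma of Begun~\cite{Beg99}. It implies that if $X$ is a finite dimensional normed space, $Y$ is a Banach space and $h:X\to Y$ is a continuous mapping with $\|h(x)-h(y)\|\le\|x-y\|+2$ for all $x,y\in X$, then $h$ is at bounded distance from a Lipschitz mapping. The next theorem shows that for $C(K)$ targets nothing of this kind survives on general convex domains.

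\begin{theorem}\label{thm:almost}
Let $K$ be the space of Theorem~\ref{thm:main}, and let $U$ be the convex set of all $u\in\ell_\infty(K)$ with $\mathrm{dist}(u,C(K))<1$. There is no uniformly continuous mapping $H:U\to C(K)$ with $\sup_{u\in U}\|H(u)-u\|<\infty$.
\end{theorem}

Indeed, any $h:U\to C(K)$ with $\|h(u)-u\|<1$ for all $u\in U$ is $1$-Lipschitz up to an additive error of $2$. By Theorem~\ref{thm:almost}, such an $h$ is at infinite distance from every uniformly continuous $C(K)$-valued mapping.

Our second purpose is to treat the most familiar $C(K)$ space that is neither separable nor injective, namely $\ell_\infty/c_0$. We index sequences by $\omega=\{0,1,2,\ldots\}$ and identify $\ell_\infty/c_0$, as a Banach lattice, with $C(\omega^*)$, where $\omega^*=\beta\omega\setminus\omega$.

\begin{theorem}\label{thm:independence}
\begin{enumerate}
\item The continuum hypothesis implies that $\ar(\ell_\infty/c_0)\le 13$.
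\item There is a ccc partial order $\PP$ which forces that $\omega^*$ has no uniformly continuous ball retraction.
\end{enumerate}
Consequently, if ZFC is consistent then it neither proves nor refutes that $\ell_\infty/c_0$ is an absolute Lipschitz retract.
\end{theorem}

Theorem~\ref{thm:main} and Theorem~\ref{thm:almost} are proved in ZFC, and their proofs do not use forcing. Theorem~\ref{thm:independence} is proved in Section~\ref{sec:independence}.

These results suggest several questions. Our space $K$ contains a copy of $[0,\omega_1]$, so its height is uncountable, whereas finite height guarantees that $\ar(C(K))<\infty$. Is there a counterexample of countable height? Is there one that is an Eberlein compactum, or one that is separable? We also do not know whether Martin's axiom together with the negation of the continuum hypothesis decides if $\ar(\ell_\infty/c_0)$ is finite.

\begin{remark}
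Two steps of the proof have analogues in~\cite{Bou87,GNS12}. There one first passes from a mapping that is Lipschitz up to an additive error to a nearby Lipschitz mapping, by forming averages whose increments reduce to boundary terms. One then compares the two ends of a long chain of scales, and uses the pigeonhole principle to single out one scale. Lemma~\ref{lem:average} and Lemma~\ref{lem:scales} below are the counterparts of these two steps. In the present setting the averaging necessarily produces discontinuous functions. A retraction would restore continuity, and a continuous function on a compact subset of a product depends, up to a small error, on finitely many coordinates. The new point is that two such functions that look at different coordinates cannot both follow a chain of small perturbations and stay close to each other.
\end{remark}

\begin{remark}
Interlacing tuples of countable ordinals were used by Kalton in~\cite{Kal11}. Combinatorial statements of the type of Lemma~\ref{lem:interlace} underlie that work, as well as the theorem of Pelant, Holick\'y and Kalenda~\cite{PHK06} that $C[0,\omega_1]$ does not embed uniformly into any $c_0(\Gamma)$. We claim no novelty for this lemma, and include its proof for completeness. Note that the presence of such tuples is not in itself an obstruction to retractions, since $\ar(C[0,\omega_1])\le 2$. The first part of Theorem~\ref{thm:independence} combines Kat\v{e}tov's description of one-point metric extensions~\cite{Kat88} with the point-by-point extension method of Aronszajn and Panitchpakdi~\cite{AP56}. The partial order in the second part is a variant of the standard one, going back to Hechler~\cite{Hec74}, that embeds a given ordered set into $\omega^\omega$ modulo finite changes.
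\end{remark}

\section{The strategy of the proof of Theorem~\ref{thm:main}}\label{sec:strategy}

Fix $m,k\in\N=\{1,2,\ldots\}$. As usual, an ordinal is identified with the set of its predecessors. For a set $T$ of ordinals, $[T]^k$ denotes the set of increasing $k$-tuples $\ba=(a_1,\ldots,a_k)$ of elements of $T$. Let $\kappa$ be an infinite cardinal. For $\ba,\bb\in[\kappa]^k$ we write $\ba\prec\bb$ if
$$
a_1<b_1<a_2<b_2<\cdots<a_k<b_k.
$$
In this case we put $a_{k+1}=\kappa$ and define
\begin{equation}\label{eq:IJ}
I(\ba,\bb)\eqdef\bigcup_{i=1}^k[a_i,b_i)\qquad\mathrm{and}\qquad J(\ba,\bb)\eqdef\bigcup_{i=1}^k[b_i,a_{i+1}).
\end{equation}
These two sets partition the interval $[a_1,\kappa)$. An integer-valued function $\phi$ on a set of ordinals will be called \emph{almost increasing} if $\phi(\alpha)\le\phi(\beta)+1$ whenever $\alpha<\beta$.

We begin with an almost extension statement, which is proved in Section~\ref{sec:average}.

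\begin{lemma}\label{lem:average}
Let $\Omega$ be a compact Hausdorff space. Suppose that $\{u_\alpha\}_{\alpha<\kappa}\subseteq C(\Omega)$ satisfy
\begin{equation}\label{eq:almost chain}
0\le u_\alpha\le m\qquad\mathrm{and}\qquad u_\alpha\le u_\beta+1\qquad\mathrm{for\ all}\ \alpha<\beta<\kappa.
\end{equation}
For $\ba\in[\kappa]^k$ define
\begin{equation}\label{eq:def f}
f_\ba\eqdef\frac{1}{km}\sum_{i=1}^k u_{a_i}\in B_{C(\Omega)}.
\end{equation}
Then there exist $\{F_\ba\}_{\ba\in[\kappa]^k}\subseteq B_{\ell_\infty(\Omega)}$ with the following properties.
\begin{itemize}
\item $\|F_\ba-f_\ba\|\le 1/m$ for all $\ba\in[\kappa]^k$.
\item $\|F_\ba-F_\bb\|\le 1/k$ whenever $\ba\prec\bb$.
\end{itemize}
\end{lemma}

Our goal is to choose $\Omega$ so that, when $k$ is much larger than $m$, no family of \emph{continuous} functions has comparable properties. We will test a candidate family on only $2m+1$ points. Given $\ba\prec\bb$, define functions on $\kappa$ by
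\begin{equation}\label{eq:test}
\phi_j\eqdef j\1_{[a_1,\kappa)}\quad (0\le j\le m)\qquad\mathrm{and}\qquad \psi_j\eqdef\phi_j+\1_{J(\ba,\bb)}\quad (0\le j<m),
\end{equation}
and let $\Phi(\ba,\bb)$ be the set of all of these functions. Each of them takes values in $\{0,\ldots,m\}$. Each is also almost increasing, since it vanishes on $[0,a_1)$ and oscillates by at most $1$ on $[a_1,\kappa)$.

\begin{lemma}\label{lem:scales}
Fix $\ba\prec\bb$ and $\sigma,\tau,\eta\ge0$. Suppose that $G,H:\Phi(\ba,\bb)\to\R$ satisfy the following conditions for all $\chi,\chi'\in\Phi(\ba,\bb)$.
\begin{itemize}
\item $\big|G(\chi)-\frac1{km}\sum_{i=1}^k\chi(a_i)\big|\le\sigma$.
\item $|G(\chi)-H(\chi)|\le\tau$.
\item If $\chi$ and $\chi'$ agree outside $J(\ba,\bb)$ then $|G(\chi)-G(\chi')|\le\eta$.
\item If $\chi$ and $\chi'$ agree outside $I(\ba,\bb)$ then $|H(\chi)-H(\chi')|\le\eta$.
\end{itemize}
Then $2\sigma+2m(\tau+\eta)\ge1$.
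\end{lemma}

\begin{proof}
The first condition gives $G(\phi_m)-G(\phi_0)\ge1-2\sigma$. Hence there is $j\in\{0,\ldots,m-1\}$ with
\begin{equation}\label{eq:good scale}
G(\phi_{j+1})-G(\phi_j)\ge\frac{1-2\sigma}{m}.
\end{equation}
By~\eqref{eq:test} we have $\psi_j-\phi_j=\1_{J(\ba,\bb)}$ and $\phi_{j+1}-\psi_j=\1_{I(\ba,\bb)}$. The other three conditions therefore yield
\begin{multline*}
G(\phi_{j+1})-G(\phi_j)=\big(G(\phi_{j+1})-H(\phi_{j+1})\big)+\big(H(\phi_{j+1})-H(\psi_j)\big)\\
+\big(H(\psi_j)-G(\psi_j)\big)+\big(G(\psi_j)-G(\phi_j)\big)\le2\tau+2\eta.
\end{multline*}
Comparing this with~\eqref{eq:good scale} completes the proof.
\end{proof}

The next lemma, proved in Section~\ref{sec:interlace}, supplies a pair $\ba\prec\bb$ for which the last two conditions of Lemma~\ref{lem:scales} will hold. Theorem~\ref{thm:main} needs only the case of finite subsets of $\omega_1$. The case of countable subsets of $\omega_2$ is used in Section~\ref{sec:independence}.

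\begin{lemma}\label{lem:interlace}
Let $\lambda$ be an infinite regular cardinal and let $\kappa=\lambda^+$. Suppose that for every $\ba\in[\kappa]^k$ we are given a set $E_\ba\subseteq\kappa$ with $|E_\ba|<\lambda$. Then there exist $\ba\prec\bb$ in $[\kappa]^k$ such that
\begin{equation}\label{eq:avoid}
E_\ba\cap J(\ba,\bb)=\emptyset\qquad\mathrm{and}\qquad E_\bb\cap I(\ba,\bb)=\emptyset.
\end{equation}
\end{lemma}

For the rest of this section $\kappa=\omega_1$. For $\xi\in[0,\omega_1]$ let $h_\xi:\omega_1\to\{0,1\}$ be the indicator of $[\xi,\omega_1)$; thus $h_{\omega_1}=0$. Let $K_{m,k}$ be the set of all almost increasing functions $\phi:\omega_1\to\{0,\ldots,m\}$ that can be written as
\begin{equation}\label{eq:steps}
\phi=\sum_{i=1}^{m+2k}s_ih_{\xi_i},\qquad\mathrm{where}\qquad s_i\in\{-1,1\}\quad\mathrm{and}\quad\xi_i\in[0,\omega_1].
\end{equation}
We equip $K_{m,k}$ with the topology of pointwise convergence. The following routine facts are also verified in Section~\ref{sec:average}.

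\begin{lemma}\label{lem:topology}
The space $K_{m,k}$ is compact, Hausdorff and scattered, and its cardinality is $\aleph_1$. It contains $\Phi(\ba,\bb)$ for all $\ba\prec\bb$ in $[\omega_1]^k$.
\end{lemma}

We now deduce the main results from these lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Omega$ be any compact Hausdorff space that contains $K_{m,k}$ as a clopen subset. For $\alpha<\omega_1$ define $u_\alpha\in C(\Omega)$ by $u_\alpha(\phi)=\phi(\alpha)$ for $\phi\in K_{m,k}$, and $u_\alpha=0$ outside $K_{m,k}$. These functions satisfy~\eqref{eq:almost chain}. Let $f_\ba$ and $F_\ba$ be as in Lemma~\ref{lem:average}. We claim that if $\sigma,\tau\ge 0$ and $\{g_\ba\}_{\ba\in[\omega_1]^k}\subseteq C(\Omega)$ satisfy
\begin{equation}\label{eq:g}
\|g_\ba-f_\ba\|\le\sigma\quad\mathrm{for\ all}\ \ba,\qquad\mathrm{and}\qquad\|g_\ba-g_\bb\|\le\tau\quad\mathrm{for\ all}\ \ba\prec\bb,
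\end{equation}
then
\begin{equation}\label{eq:key}
2\sigma+2m\tau\ge1.
\end{equation}

To prove this, fix $\eta>0$. For each $\ba$, the set
$$
\left\{(\phi,\psi)\in K_{m,k}\times K_{m,k}:\ |g_\ba(\phi)-g_\ba(\psi)|\ge\eta\right\}
$$
is compact and disjoint from the diagonal. It is covered by the open sets $\{(\phi,\psi):\ \phi(\alpha)\ne\psi(\alpha)\}$, where $\alpha<\omega_1$, and hence by finitely many of them. So there is a finite set $E_\ba\subseteq\omega_1$ such that
\begin{equation}\label{eq:finite dependence}
\forall\,\phi,\psi\in K_{m,k},\qquad\phi|_{E_\ba}=\psi|_{E_\ba}\implies|g_\ba(\phi)-g_\ba(\psi)|<\eta.
\end{equation}
Lemma~\ref{lem:interlace} with $\lambda=\omega$ provides $\ba\prec\bb$ satisfying~\eqref{eq:avoid}. Let $G$ and $H$ be the restrictions of $g_\ba$ and $g_\bb$ to the subset $\Phi(\ba,\bb)$ of $K_{m,k}$. The first two conditions of Lemma~\ref{lem:scales} follow from~\eqref{eq:g}, and the last two follow from~\eqref{eq:avoid} and~\eqref{eq:finite dependence}. Hence $2\sigma+2m(\tau+\eta)\ge1$. Letting $\eta\to0$ gives~\eqref{eq:key}.

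Suppose now that $R$ is a ball retraction for $\Omega$, and set $g_\ba=R(F_\ba)$. Since $R(f_\ba)=f_\ba$, Lemma~\ref{lem:average} shows that~\eqref{eq:g} holds with $\sigma=w_R(1/m)$ and $\tau=w_R(1/k)$. By~\eqref{eq:key}, $R$ satisfies~\eqref{eq:quantitative}.

Finally, let $K$ be the one-point compactification of the topological sum of the spaces $\{K_{m,k}\}_{m,k\in\N}$. By Lemma~\ref{lem:topology}, $K$ is scattered and $|K|=\aleph_1$. Each $K_{m,k}$ is clopen in $K$, so a ball retraction $R$ for $K$ satisfies~\eqref{eq:quantitative} for all $m,k\in\N$. If $R$ were uniformly continuous then we could choose first $m$ with $w_R(1/m)<1/4$, and then $k$ with $w_R(1/k)<1/(4m)$. This contradicts~\eqref{eq:quantitative}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:almost}]
Suppose that $H:U\to C(K)$ is uniformly continuous, and that $\|H(u)-u\|\le c$ for all $u\in U$. Fix $m,k\in\N$, and use the notation of the previous proof with $\Omega=K$. We have $\|\frac m2F_\ba-\frac m2f_\ba\|\le\frac12$, so $\frac m2F_\ba\in U$. The functions $g_\ba=\frac2mH(\frac m2F_\ba)$ satisfy~\eqref{eq:g} with
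$$
\sigma=\frac{2c+1}{m}\qquad\mathrm{and}\qquad\tau=\frac2m\,w_H\left(\frac{m}{2k}\right).
$$
By~\eqref{eq:key} we get $(4c+2)/m+4w_H(m/(2k))\ge1$. This is false if $m>8c+4$ and $k$ is large enough.
\end{proof}

\section{Proof of Lemma~\ref{lem:average} and Lemma~\ref{lem:topology}}\label{sec:average}

\begin{proof}[Proof of Lemma~\ref{lem:average}]
For $\alpha<\kappa$ let $v_\alpha=\sup_{\beta\le\alpha}u_\beta$, the supremum being taken pointwise on $\Omega$. The functions $v_\alpha$ need not be continuous, but they are nondecreasing in $\alpha$, and by~\eqref{eq:almost chain} they satisfy
\begin{equation}\label{eq:envelope}
u_\alpha\le v_\alpha\le\min\{u_\alpha+1,m\}.
\end{equation}
Define $F_\ba=\frac1{km}\sum_{i=1}^kv_{a_i}$. By~\eqref{eq:envelope} we have $0\le F_\ba\le1$ and $0\le F_\ba-f_\ba\le1/m$. If $\ba\prec\bb$ then $v_{a_i}\le v_{b_i}$ for $i\le k$, and $v_{b_i}\le v_{a_{i+1}}$ for $i<k$. Therefore
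\begin{equation*}
0\le km\,(F_\bb-F_\ba)\le\sum_{i=1}^{k-1}\left(v_{a_{i+1}}-v_{a_i}\right)+\left(v_{b_k}-v_{a_k}\right)=v_{b_k}-v_{a_1}\le m.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:topology}]
For $\alpha<\omega_1$ we have $h_\xi(\alpha)=1$ if and only if $\xi\le\alpha$, and $[0,\alpha]$ is clopen in $[0,\omega_1]$. Thus $\xi\mapsto h_\xi$ is continuous. It follows that~\eqref{eq:steps} defines a continuous mapping $q$ from the compact space $Z=(\{-1,1\}\times[0,\omega_1])^{m+2k}$ to the Hausdorff space $\mathbb Z^{\omega_1}$. Being almost increasing with values in $\{0,\ldots,m\}$ is a closed condition, so $K_{m,k}$ is a closed subset of $q(Z)$. In particular it is compact and $|K_{m,k}|\le\aleph_1$. Since $h_{\omega_1}=0$, sums with fewer than $m+2k$ terms are also of the form~\eqref{eq:steps}. So $K_{m,k}$ contains every $h_\xi$, and $|K_{m,k}|=\aleph_1$.

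The space $Z$ is scattered, being a finite product of scattered spaces. Let $P\subseteq K_{m,k}$ be nonempty and closed. By Zorn's lemma and compactness there is a minimal closed set $Z_0\subseteq Z$ with $q(Z_0)=P$. Let $z$ be an isolated point of $Z_0$. By minimality, the compact set $q(Z_0\setminus\{z\})$ equals $P\setminus\{q(z)\}$. Hence $q(z)$ is isolated in $P$, and $K_{m,k}$ is scattered.

Lastly, the functions in~\eqref{eq:test} can be written as
$$
\phi_j=jh_{a_1}\qquad\mathrm{and}\qquad\psi_j=jh_{a_1}+\sum_{i=1}^kh_{b_i}-\sum_{i=2}^kh_{a_i}.
$$
Each of these is a signed sum of at most $m+2k$ functions of the form $h_\xi$. We already observed that they are almost increasing with values in $\{0,\ldots,m\}$, so they belong to $K_{m,k}$.
\end{proof}

\section{Proof of Lemma~\ref{lem:interlace}}\label{sec:interlace}

We use two standard facts; see~\cite[Ch.~8]{Jec03}. The first is that the set $T$ of all ordinals $\alpha<\kappa$ of cofinality $\lambda$ is stationary in $\kappa$. The second is Fodor's lemma: if $S\subseteq\kappa$ is stationary and $\gamma:S\to\kappa$ satisfies $\gamma(\alpha)<\alpha$ for all $\alpha\in S$, then $\gamma$ is constant on a stationary subset of $S$.

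For $\ba\in[T]^k$ and $i\in\{1,\ldots,k+1\}$, let $\gamma_i(\ba)$ be the least ordinal that is larger than every element of $E_\ba\cap[0,a_i)$. Recall here that $a_{k+1}=\kappa$. The cofinality of $a_i$ is at least $\lambda$ and $|E_\ba|<\lambda$, so $\gamma_i(\ba)<a_i$.

We proceed by downward induction on $j\in\{0,\ldots,k-1\}$. For every $\bu=(u_1,\ldots,u_j)\in[T]^j$ we will define ordinals $\gamma_1(\bu),\ldots,\gamma_{j+1}(\bu)<\kappa$ and a stationary set $T_\bu\subseteq T$, all of whose elements exceed the entries of $\bu$, such that
\begin{equation}\label{eq:stabilized}
\forall\,\alpha\in T_\bu,\ \forall\,i\le j+1,\qquad\gamma_i(\bu,\alpha)=\gamma_i(\bu),
\end{equation}
and
\begin{equation}\label{eq:regressive}
\forall\,i\le j,\qquad\gamma_i(\bu)<u_i.
\end{equation}
We have just seen that~\eqref{eq:regressive} holds for tuples of length $k$. Suppose that it holds for tuples of length $j+1$, and fix $\bu\in[T]^j$. For every $\alpha\in T$ that exceeds the entries of $\bu$, and every $i\le j+1$, we then have $\gamma_i(\bu,\alpha)<\alpha$. Applying Fodor's lemma $j+1$ times gives a stationary set $T_\bu$ on which all the functions $\alpha\mapsto\gamma_i(\bu,\alpha)$, $i\le j+1$, are constant. Let $\gamma_i(\bu)$ be these constant values. Then~\eqref{eq:stabilized} holds by definition, and~\eqref{eq:regressive} for $\bu$ follows from~\eqref{eq:regressive} for $(\bu,\alpha)$ with any $\alpha\in T_\bu$. This completes the induction.

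Stationary sets are unbounded in $\kappa$. We may therefore choose $a_1<b_1<a_2<\cdots<a_k<b_k$, one after the other, so that for every $i\in\{1,\ldots,k\}$,
\begin{align*}
a_i&\in T_{(a_1,\ldots,a_{i-1})}&&\mathrm{and}&a_i&\ge\gamma_i(b_1,\ldots,b_{i-1}),\\
b_i&\in T_{(b_1,\ldots,b_{i-1})}&&\mathrm{and}&b_i&\ge\gamma_{i+1}(a_1,\ldots,a_i).
\end{align*}
Repeated use of~\eqref{eq:stabilized} shows that for every $i\in\{1,\ldots,k\}$,
$$
\gamma_{i+1}(\ba)=\gamma_{i+1}(a_1,\ldots,a_i)\le b_i\qquad\mathrm{and}\qquad\gamma_i(\bb)=\gamma_i(b_1,\ldots,b_{i-1})\le a_i.
$$
The first inequality says that $E_\ba\cap[b_i,a_{i+1})=\emptyset$, and the second says that $E_\bb\cap[a_i,b_i)=\emptyset$. By~\eqref{eq:IJ}, this is~\eqref{eq:avoid}.\qed

\section{Proof of Theorem~\ref{thm:independence}}\label{sec:independence}

Throughout this section $Y=\ell_\infty/c_0$. The norm of the class of a bounded sequence $x$ is $\limsup_{n\to\infty}|x(n)|$. The first part of the theorem relies on the following classical property of $Y$.

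\begin{lemma}\label{lem:balls}
Suppose that $\{x_i\}_{i\in\N}\subseteq Y$ and $\{r_i\}_{i\in\N}\subseteq[0,\infty)$ satisfy $\|x_i-x_j\|\le r_i+r_j$ for all $i,j\in\N$. Then there is $z\in Y$ with $\|z-x_i\|\le r_i$ for all $i\in\N$.
\end{lemma}

\begin{proof}
Represent each $x_i$ by a bounded sequence. Choose $N_1<N_2<\cdots$ such that $x_i(n)-r_i\le x_j(n)+r_j+1/s$ whenever $i,j\le s$ and $n\ge N_s$. Put $z(n)=0$ for $n<N_1$, and $z(n)=\max_{i\le s}(x_i(n)-r_i)$ for $N_s\le n<N_{s+1}$. For $n$ in the latter range and $j\le s$ we have $|z(n)-x_j(n)|\le r_j+1/s$. Thus $z$ is bounded, and its class has the required property.
\end{proof}

\begin{proof}[Proof of part (1) of Theorem~\ref{thm:independence}]
Assume that $2^{\aleph_0}=\aleph_1$. Let $W$ be the set of all functions $v:Y\to[0,\infty)$ such that
\begin{equation}\label{eq:katetov}
\forall\,y,y'\in Y,\qquad|v(y)-v(y')|\le\|y-y'\|\le v(y)+v(y'),
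\end{equation}
and for which there is a countable set $S_v\subseteq Y$ with
\begin{equation}\label{eq:support}
\forall\,y\in Y,\qquad v(y)=\inf_{s\in S_v}\big(v(s)+\|s-y\|\big).
\end{equation}
Equip $W$ with the metric $d_W(v,v')=\sup_{y\in Y}|v(y)-v'(y)|$, which is finite by~\eqref{eq:katetov}. We identify each $y\in Y$ with the function $\|y-\cdot\|\in W$. By~\eqref{eq:katetov} we then have $d_W(v,y)=v(y)$ for all $v\in W$ and $y\in Y$; in particular $Y$ is isometrically contained in $W$. An element $v\in W$ is determined by its restriction to $S_v$, so $|W|=2^{\aleph_0}=\aleph_1$.

We first construct a $1$-Lipschitz retraction $Q:W\to Y$. Well-order $W\setminus Y$ so that every element has countably many predecessors. Fix $v\in W\setminus Y$, let $V$ be the set of its predecessors, and suppose that $Q$ is already defined and $1$-Lipschitz on $Y\cup V$, and is the identity on $Y$. For $s,s'$ in the countable set $S_v\cup V$ we have $\|Q(s)-Q(s')\|\le d_W(s,v)+d_W(v,s')$. By Lemma~\ref{lem:balls} there is $z\in Y$ with $\|z-Q(s)\|\le d_W(v,s)$ for all $s\in S_v\cup V$. By~\eqref{eq:support}, every $y\in Y$ satisfies
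$$
\|z-y\|\le\inf_{s\in S_v}\big(\|z-s\|+\|s-y\|\big)\le v(y)=d_W(v,y).
$$
Hence setting $Q(v)=z$ keeps $Q$ $1$-Lipschitz, and transfinite recursion yields the desired retraction.

Now let $(M,d)$ be a metric space containing $Y$. It remains to find a $13$-Lipschitz mapping from $M$ to $W$ that fixes $Y$ pointwise. Enumerate $Y=\{y_\alpha\}_{\alpha<\omega_1}$. For $x\in M$ write $\rho(x)=d(x,Y)$ and $\rho_\alpha(x)=\inf_{\beta<\alpha}d(x,y_\beta)$, with $\rho_0(x)=\infty$. Define
$$
P_\alpha(x)\eqdef4\max\{2\rho(x)-\rho_\alpha(x),0\},
$$
and define $v_x:Y\to[0,\infty)$ by
\begin{equation}\label{eq:def v}
v_x(y)\eqdef\inf_{\alpha<\omega_1}\big(d(y,y_\alpha)+d(y_\alpha,x)+P_\alpha(x)\big).
\end{equation}
Each $P_\alpha$ is $12$-Lipschitz, so $|v_x(y)-v_{x'}(y)|\le13d(x,x')$ for all $x,x'\in M$ and $y\in Y$. The function $v_x$ is $1$-Lipschitz and $v_x(y)\ge d(x,y)$, so it satisfies~\eqref{eq:katetov}. If $x\in Y$ then $P_\alpha(x)=0$ for all $\alpha$, and $v_x=\|x-\cdot\|$.

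We finally check~\eqref{eq:support} for $x\in M\setminus Y$. Since $Y$ is complete, $\rho(x)>0$. Let $\gamma$ be the least ordinal with $d(x,y_\gamma)\le2\rho(x)$. Then $\rho_\gamma(x)\ge2\rho(x)$, so $P_\gamma(x)=0$. The infimum defining $\rho(x)$ is approached along a sequence, so there is $\beta\in(\gamma,\omega_1)$ with $\rho_\alpha(x)=\rho(x)$ for all $\alpha\ge\beta$. For such $\alpha$ and every $y\in Y$,
\begin{multline*}
d(y,y_\alpha)+d(y_\alpha,x)+P_\alpha(x)\ge d(y,x)+4\rho(x)\\
\ge d(y,x)+2d(x,y_\gamma)\ge d(y,y_\gamma)+d(y_\gamma,x)+P_\gamma(x).
\end{multline*}
The infimum in~\eqref{eq:def v} may therefore be restricted to $\alpha<\beta$. Since $v_x(y_\alpha)\le d(y_\alpha,x)+P_\alpha(x)$ and $v_x$ is $1$-Lipschitz, \eqref{eq:support} holds for $v_x$ with the countable set $\{y_\alpha\}_{\alpha<\beta}$. Thus $v_x\in W$, and $x\mapsto Q(v_x)$ is a $13$-Lipschitz retraction from $M$ onto $Y$.
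\end{proof}

For the second part of the theorem we use only the basic facts on forcing, as presented in~\cite[Ch.~14]{Jec03}. Let $\kappa$ be the cardinal $\omega_2$ of the ground model. A condition in $\PP$ is a triple $p=(A_p,n_p,t_p)$, where $A_p\subseteq\kappa$ is finite, $n_p\in\omega$, and $t_p:A_p\times n_p\to\omega$. We write $q\le p$, and say that $q$ extends $p$, if $A_p\subseteq A_q$, $n_p\le n_q$, $t_q$ extends $t_p$, and
\begin{equation}\label{eq:order}
\forall\,n\in[n_p,n_q),\qquad t_q(\cdot,n)\ \mathrm{is\ almost\ increasing\ on}\ A_p.
\end{equation}
For $X\subseteq\kappa$ let $p|X$ be the condition obtained from $p$ by restricting $t_p$ to $(A_p\cap X)\times n_p$. Note that $q\le p$ implies $q|X\le p|X$.

\begin{lemma}\label{lem:forcing}
The partial order $\PP$ is ccc. Moreover, suppose that $X\subseteq\kappa$, that $q,q'\in\PP$ satisfy $q|X=q'|X$, and that $r\in\PP$ satisfies $A_r\subseteq X$. If $r$ is compatible with $q$, then $r$ is compatible with $q'$.
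\end{lemma}

\begin{proof}
By the $\Delta$-system lemma, every uncountable subset of $\PP$ contains two distinct conditions $p,p'$ such that $n_p=n_{p'}$ and $t_p,t_{p'}$ agree on their common domain. Then $(A_p\cup A_{p'},n_p,t_p\cup t_{p'})$ extends both. This proves the first assertion.

For the second, take a common extension of $r$ and $q$, and let $s$ be its restriction to $X$. Then $A_s\subseteq X$, $s\le r$ and $s\le q|X=q'|X$. It suffices to find a common extension of $s$ and $q'$. The functions $t_s$ and $t_{q'}$ agree on their common domain. Extend their union to a function $t$ on $(A_s\cup A_{q'})\times n_s$ as follows. The undefined entries are the pairs $(\alpha,n)$ with $\alpha\in A_{q'}\setminus X$ and $n\in[n_{q'},n_s)$. For such a pair put $t(\alpha,n)=t_s(\alpha',n)$, where $\alpha'$ is the largest element of $A_{q'}\cap X$ below $\alpha$, and put $t(\alpha,n)=0$ if there is no such element. For $n\in[n_{q'},n_s)$ the function $t_s(\cdot,n)$ is nonnegative and almost increasing on $A_{q'}\cap X$. Therefore $t(\cdot,n)$ is almost increasing on $A_{q'}$. So $(A_s\cup A_{q'},n_s,t)$ extends both $s$ and $q'$.
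\end{proof}

\begin{proof}[Proof of part (2) of Theorem~\ref{thm:independence}]
For $\alpha<\kappa$ and $n\in\omega$, the conditions $p$ with $\alpha\in A_p$ and $n_p>n$ are dense, as one sees by adding zero entries. So in a generic extension, the union of the functions $t_p$ over the generic filter defines sequences $\{x_\alpha\}_{\alpha<\kappa}\subseteq\omega^\omega$. By~\eqref{eq:order}, if $\alpha<\beta$ then $x_\alpha(n)\le x_\beta(n)+1$ for all large $n$. Hence, for every $m\in\N$, the classes $u_\alpha\in Y=C(\omega^*)$ of the sequences $\min\{x_\alpha,m\}$ satisfy~\eqref{eq:almost chain}.

Suppose that in some generic extension $\omega^*$ has a uniformly continuous ball retraction $R$. Choose $m$ with $w_R(1/m)<1/5$, and then $k$ with $w_R(1/k)<1/(5m)$. Apply Lemma~\ref{lem:average} to $\{u_\alpha\}_{\alpha<\kappa}$, and let $g_\ba:\omega\to\mathbb Q$ be a rational representative of $R(F_\ba)$. Then for every $\ba\in[\kappa]^k$ and all large $n$,
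\begin{equation}\label{eq:forced 1}
\left|g_\ba(n)-\frac1{km}\sum_{i=1}^k\min\{x_{a_i}(n),m\}\right|\le\frac15.
\end{equation}
Also, for every $\ba\prec\bb$ and all large $n$,
\begin{equation}\label{eq:forced 2}
|g_\ba(n)-g_\bb(n)|\le\frac1{5m}.
\end{equation}
By the forcing theorem and the maximal principle, in the ground model there are $m,k\in\N$, a condition $p_0$, and names $\{\dot g_\ba\}_{\ba\in[\kappa]^k}$ for elements of $\mathbb Q^\omega$, such that $p_0$ forces both of these assertions. From now on we work in the ground model.

For every $\ba\in[\kappa]^k$ and $n\in\omega$, fix a maximal antichain $D_{\ba,n}$ of conditions that decide the value of $\dot g_\ba(n)$. Since $\PP$ is ccc, the set
$$
E_\ba\eqdef\bigcup_{n\in\omega}\ \bigcup_{r\in D_{\ba,n}}A_r
$$
is countable. We record the following consequence of Lemma~\ref{lem:forcing}.
\begin{itemize}
\item[$(*)$] If $E_\ba\subseteq X\subseteq\kappa$, $q|X=q'|X$, and both $q$ and $q'$ decide $\dot g_\ba(n)$, then they force the same value for it.
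\end{itemize}
Indeed, some $r\in D_{\ba,n}$ is compatible with $q$, hence also with $q'$, and both values must equal the one forced by $r$.

Lemma~\ref{lem:interlace} with $\lambda=\omega_1$ provides $\ba\prec\bb$ satisfying~\eqref{eq:avoid}. Choose $p\le p_0$ and $n_0\in\omega$ such that $p$ forces~\eqref{eq:forced 1} and~\eqref{eq:forced 2}, for this pair $\ba,\bb$, for all $n\ge n_0$. By extending $p$ we may assume that $a_1,\ldots,a_k\in A_p$ and $n_p\ge n_0$. Write $N=n_p$.

Let $q\le p$ satisfy $n_q>N$, and let $\chi\in\Phi(\ba,\bb)$. Denote by $q^\chi$ the condition obtained from $q$ by replacing $t_q(\alpha,N)$ with $\chi(\alpha)$ for every $\alpha\in A_p$. Since $\chi$ is almost increasing, $q^\chi\le p$. This operation changes no entry outside $A_p\times\{N\}$. Consequently, if $r\le q^\chi$ then $r^\chi=r$, and $r^{\chi'}\le q^{\chi'}$ for every $\chi'\in\Phi(\ba,\bb)$.

Start with any $q\le p$ such that $n_q>N$. Run through the finitely many $\chi\in\Phi(\ba,\bb)$, each time replacing $q$ by an extension of $q^\chi$ that decides both $\dot g_\ba(N)$ and $\dot g_\bb(N)$. By the previous paragraph, we end with a condition $q$ such that for \emph{every} $\chi\in\Phi(\ba,\bb)$ there are rational numbers $G(\chi),H(\chi)$ for which $q^\chi$ forces
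$$
\dot g_\ba(N)=G(\chi)\qquad\mathrm{and}\qquad\dot g_\bb(N)=H(\chi).
$$

We now verify the conditions of Lemma~\ref{lem:scales}. The condition $q^\chi$ extends $p$, and it forces $x_{a_i}(N)=\chi(a_i)\le m$ for all $i\le k$. So~\eqref{eq:forced 1} and~\eqref{eq:forced 2} give the first two conditions, with $\sigma=1/5$ and $\tau=1/(5m)$. If $\chi$ and $\chi'$ agree on $X=\kappa\setminus J(\ba,\bb)$ then $q^\chi|X=q^{\chi'}|X$. By~\eqref{eq:avoid} we have $E_\ba\subseteq X$, so $(*)$ yields $G(\chi)=G(\chi')$. In the same way, if $\chi$ and $\chi'$ agree on $\kappa\setminus I(\ba,\bb)$, which contains $E_\bb$, then $H(\chi)=H(\chi')$. Thus the last two conditions hold with $\eta=0$. Lemma~\ref{lem:scales} now gives $4/5\ge1$, a contradiction.
\end{proof}

Since the continuum hypothesis is consistent relative to ZFC, the final assertion of Theorem~\ref{thm:independence} follows from its two parts.

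\begin{thebibliography}{99}

\bibitem{AP56}
N.~Aronszajn and P.~Panitchpakdi.
\newblock Extension of uniformly continuous transformations and hyperconvex metric spaces.
\newblock {\em Pacific J. Math.}, 6:405--439, 1956.

\bibitem{Beg99}
B.~Begun.
\newblock A remark on almost extensions of Lipschitz functions.
\newblock {\em Israel J. Math.}, 109:151--155, 1999.

\bibitem{Ben77}
Y.~Benyamini.
\newblock An $M$-space which is not isomorphic to a $C(K)$ space.
\newblock {\em Israel J. Math.}, 28:98--102, 1977.

\bibitem{BL00}
Y.~Benyamini and J.~Lindenstrauss.
\newblock {\em Geometric nonlinear functional analysis. Vol.~1}.
\newblock Amer. Math. Soc. Colloq. Publ. 48, 2000.

\bibitem{Bou87}
J.~Bourgain.
\newblock Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms.
\newblock In {\em Geometrical aspects of functional analysis (1985/86)}, Lecture Notes in Math. 1267, pages 157--167. Springer, 1987.

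\bibitem{DGZ90}
R.~Deville, G.~Godefroy, and V.~Zizler.
\newblock The three space problem for smooth partitions of unity and $C(K)$-spaces.
\newblock {\em Math. Ann.}, 288:613--625, 1990.

\bibitem{GNS12}
O.~Giladi, A.~Naor, and G.~Schechtman.
\newblock Bourgain's discretization theorem.
\newblock {\em Ann. Fac. Sci. Toulouse Math. (6)}, 21:817--837, 2012.

\bibitem{Hec74}
S.~H. Hechler.
\newblock On the existence of certain cofinal subsets of ${}^\omega\omega$.
\newblock In {\em Axiomatic set theory}, Proc. Sympos. Pure Math. 13, Part II, pages 155--173. Amer. Math. Soc., 1974.

\bibitem{Jec03}
T.~Jech.
\newblock {\em Set theory}.
\newblock Third millennium edition, Springer, 2003.

\bibitem{Kal07}
N.~J. Kalton.
\newblock Extending Lipschitz maps into $C(K)$-spaces.
\newblock {\em Israel J. Math.}, 162:275--315, 2007.

\bibitem{Kal11}
N.~J. Kalton.
\newblock Lipschitz and uniform embeddings into $\ell_\infty$.
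\newblock {\em Fund. Math.}, 212:53--69, 2011.

\bibitem{Kat88}
M.~Kat\v{e}tov.
\newblock On universal metric spaces.
\newblock In {\em General topology and its relations to modern analysis and algebra, VI (Prague, 1986)}, pages 323--330. Heldermann, 1988.

\bibitem{Lin64}
J.~Lindenstrauss.
\newblock On nonlinear projections in Banach spaces.
\newblock {\em Michigan Math. J.}, 11:263--287, 1964.

\bibitem{PHK06}
J.~Pelant, P.~Holick\'y, and O.~F.~K. Kalenda.
\newblock $C(K)$ spaces which cannot be uniformly embedded into $c_0(\Gamma)$.
\newblock {\em Fund. Math.}, 192:245--254, 2006.

\bibitem{MonNor}
{\em Absolute Lipschitz retractions onto $C(K)$ for monotonically normal compact spaces}.
\newblock Preprint, arXiv:2612.15848, 2026.

\end{thebibliography}
\end{document}
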